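\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,sectsty}
\usepackage{hyperref}
\allsectionsfont{\centering}

\newcommand{\D}{\mathscr D_{\mathrm T}}
\newcommand{\lt}{\le_{\mathrm T}}
\newcommand{\gt}{\ge_{\mathrm T}}
\newcommand{\nlt}{\not\le_{\mathrm T}}
\newcommand{\et}{\equiv_{\mathrm T}}
\newcommand{\restrict}{\mathord{\upharpoonright}}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}{Question}

\begin{document}
\title{Turing ideals containing $\mathbf 0''$ have only the trivial automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $I$ and $J$ be ideals of Turing degrees that contain $\mathbf 0''$. It is shown that every order isomorphism from $I$ onto $J$ is the identity. In particular, the degrees below $\mathbf 0''$ form a rigid partial order. The same conclusion holds for the parts of two ideals above degrees $\mathbf c$ and $\mathbf d$, provided that the ideals contain $\mathbf c''$ and $\mathbf d''$ respectively.
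\end{abstract}
\tableofcontents
\newpage

\section{Introduction}

Write $\D$ for the partial order of the Turing degrees. We consider the local form of the automorphism problem.

\begin{que}\label{which}
Which ideals of $\D$ are rigid?
\end{que}

\begin{df}
An \emph{ideal} is a nonempty set of degrees that is closed downward and under joins. For an ideal $I$ and $\mathbf c\in I$, let $I(\ge\mathbf c)=\{\mathbf x\in I:\mathbf x\ge\mathbf c\}$. A partial order is \emph{rigid} if its only automorphism is the identity.
\end{df}

Most work on Question \ref{which} concerns $\D$ itself. Every automorphism of $\D$ fixes a cone pointwise, by Nerode and Shore \cite{NS}, and the base of the cone can be taken to be $\mathbf 0''$, by Slaman and Woodin \cite{SW}. Kjos-Hanssen proved that an automorphism is trivial if it is induced by a permutation of $\omega$ \cite{KH}, or by a bi-uniformly $E_0$-invariant homeomorphism \cite{KH2}. All such hypotheses were removed in 2026.

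\begin{thm}[OpenAI \cite{OAI}]\label{global}
$\D$ is rigid.
\end{thm}

The proof of Theorem \ref{global} takes the Borel representation of an automorphism found in \cite{SW} and applies Baire category on the real line. This does not apply to an automorphism of a proper ideal, since the ideal may be countable and the automorphism is not given with an extension to $\D$. For jump ideals containing $\mathbf 0^{(\omega)}$, Shore \cite{Sh07} showed that automorphisms fix the degrees above $\mathbf 0''$. For the degrees below $\mathbf 0'$, Slaman and Soskova \cite{SlSo} showed that there are at most countably many automorphisms. Some assumption on the ideal is needed for rigidity, as the four-element Boolean algebra occurs as an ideal \cite{Lerman}.

\begin{thm}\label{main}
Let $I$ and $J$ be ideals, and let $\mathbf c$ and $\mathbf d$ be degrees with $\mathbf c''\in I$ and $\mathbf d''\in J$. If
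\[
\pi:I(\ge\mathbf c)\to J(\ge\mathbf d)
\]
is an order isomorphism, then $\mathbf c=\mathbf d$, $I=J$, and $\pi$ is the identity.
\end{thm}

The ideals need not be closed under the jump, and $\pi$ need not be definable. The following are special cases.

\begin{cor}\label{cases}
\leavevmode
\begin{enumerate}[(i)]
\item Every ideal containing $\mathbf 0''$ is rigid, and no two such ideals are isomorphic. In particular $\D(\le\mathbf 0'')$ is rigid, and so is every jump ideal.
\item The intervals $[\mathbf c,\mathbf a]$ with $\mathbf a\ge\mathbf c''$ are rigid and pairwise nonisomorphic.
\item The cones $\D(\ge\mathbf c)$ are rigid and pairwise nonisomorphic.
\end{enumerate}
\end{cor}

Part (i) includes Theorem \ref{global}, and with it the main theorem of \cite{KH}. Part (iii) sharpens Shore's refutation of the homogeneity conjecture \cite{Sh79}. We do not settle whether $\D(\le\mathbf 0')$ is rigid; see Section \ref{below}.

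Our proof uses neither Theorem \ref{global} nor the representation theorem of \cite{SW}. Sections \ref{two}--\ref{jumpsec} show that $\pi$ preserves the jump where it is needed. The codings used there lose two jumps, and so they cannot tell the sets below $\emptyset''$ apart. Section \ref{codes} introduces a coding without this loss: whatever is coded over $Z$ is computable in $Z$. In Section \ref{uniform} these codes and an effective category argument take the place of a Borel representation. The last step borrows from \cite{OAI} the idea of iterating two fixed reductions, one leading out of a neighborhood and one leading back. The plan of recovering a parameter, removing an auxiliary real by cone avoidance, and passing to the inverse map is already present in \cite{KH}.

\section{Forcing setup}

A \emph{space} is an infinite computable product of copies of $2$, $\omega$ and $\Z$. Its points are called \emph{reals}. Sets are points of $2^\omega$, and bits and sets are added modulo $2$. A \emph{condition} $q$ specifies finitely many coordinates, and $[q]$ is the set of reals extending it. A $Z$-computable homeomorphism is always assumed to have a $Z$-computable inverse.

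\begin{df}
A set of reals is \emph{$Z$-open} if it is the union of the $[q]$ over a $Z$-c.e.\ set of conditions. A \emph{$Z$-comeager class} is the intersection of a uniformly $Z$-open sequence of dense sets. A real is \emph{$1$-generic over $Z$} if it lies on the boundary of no $Z$-open set, and \emph{$2$-generic over $Z$} if it is $1$-generic over $Z'$.
\end{df}

A $Z$-comeager class has a $Z$-computable member in every $[q]$. These classes are closed under finite intersections and $Z$-computable homeomorphisms. The reals that are $n$-generic over $Z$ form a $Z^{(n)}$-comeager class.

\begin{lem}\label{facts}
Let $n\in\{1,2\}$.
\begin{enumerate}[(i)]
\item Being $n$-generic over $Z$ is preserved by $Z$-computable homeomorphisms and by prefixing a finite string. A pair $(G,H)$ is $n$-generic over $Z$ iff $G$ is $n$-generic over $Z$ and $H$ is $n$-generic over $Z\oplus G$.
\item If $G$ is $n$-generic over $Z$, then $G\nlt Z$ and $(Z\oplus G)^{(n)}\et Z^{(n)}\oplus G$.
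\item If $G$ is $1$-generic over $Z$, $X,Y\lt Z$ and $X\lt Y\oplus G$, then $X\lt Y$. Hence if $(G_0,G_1)$ is $1$-generic over $Z$, the degree of $Z$ is the meet of the degrees of $Z\oplus G_0$ and $Z\oplus G_1$.
\item If $Y\nlt Z$, then $\{G:Y\nlt Z\oplus G\}$ contains a $(Z'\oplus Y)$-comeager class.
\item If $G$ is $2$-generic over $Z$ and belongs to a $\Pi^0_2(Z)$ class, then for some $q\subset G$ the class contains every real in $[q]$ that is $1$-generic over $Z$. On the reals that are $2$-generic over $Z$, each $\Sigma^0_3(Z)$ class agrees with a $Z''$-open set, uniformly in its index.
\item If $Z'\lt A$, there is a pair $(G_0,G_1)$, $1$-generic over $Z$, with $Z'\oplus G_0\et Z'\oplus G_1\et A$.
\item If $B$ is c.e.\ in $Z$ and $B\nlt Z$, then $Z\oplus B$ computes a real that is $1$-generic over $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
These facts are standard; see \cite{Jo,Soare}, and \cite{Yu} for the statement on pairs. We recall the reasons for (iii)--(vi).

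In (iii), let $X=\Phi^{Y\oplus G}$. Some $q\subset G$ has no extension giving a wrong value of $X$, so $Y$ computes $X$ by searching above $q$. In (iv), use for each functional the conditions that give a wrong value of $Y$ or have no splitting above them.

In (v), let the class be $\bigcap_k\mathcal U_k$. The union of the interiors of the complements of the $\mathcal U_k$ is $Z'$-open and omits $G$. Hence for some $q\subset G$ every $\mathcal U_k$ is dense in $[q]$. This property of $q$ is $\Pi^0_2(Z)$, and it puts every $1$-generic over $Z$ in $[q]$ into the class. Both assertions follow.

In (vi), run Friedberg's construction on pairs of strings of equal length, appending the bit $A(e)$ to both strings after the $e$th dense set has been met.
\end{proof}

We use (i) and (ii) without mention. A function $h$ \emph{escapes} $f$ if $h(m)>f(m)$ for infinitely many $m$. The next lemma is a form of the method of Jockusch and Posner \cite{JP78}.

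\begin{lem}\label{escape}
Let $\mathcal C$ be a $Z'$-comeager class and $q$ a condition. There is $f\lt Z'$ such that $Z\oplus h$ computes a member of $\mathcal C\cap[q]$ whenever $h$ escapes $f$.
\end{lem}
\begin{proof}
Identify conditions with their code numbers. Choose $\gamma\lt Z'$ such that $\gamma(r)>r$ is an extension of $r$ that is defined on the first $r$ coordinates and forces membership in the first $r$ dense sets. Let $\gamma_t$ be a $Z$-computable approximation to $\gamma$. Let $f(m)$ be the least stage after which $\gamma_t(r)$ is constant for all $r\le m$.

We may assume that $h$ is nondecreasing. Put $q_0=q$. Given $q_n$, search for an extension $r>q_n$ of $q_n$ and a stage $t\ge h(r)$ with $\gamma_t(q_n)=r$, and put $q_{n+1}=r$. The search ends, since $r=\gamma(q_n)$ qualifies. If $q_n\le m<q_{n+1}$ and $h(m)>f(m)$, then $q_{n+1}=\gamma(q_n)$. This happens for infinitely many $n$, so $\bigcup_nq_n\in\mathcal C\cap[q]$.
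\end{proof}

We also need the join theorem for the double jump, in the form stated in \cite{Kihara}.

\begin{thm}[Shore and Slaman \cite{ShSl}]\label{join}
If $R\nlt X'$, then there is $Y\gt X$ with $Y''\lt R\oplus X''\lt R\oplus Y$.
\end{thm}

From now on $\pi$ is as in Theorem \ref{main}, $\rho=\pi^{-1}$, $C\in\mathbf c$ and $D\in\mathbf d$. We write $X\in I$ if the degree of $X$ lies in $I$. For such $X$, let $\pi(X)$ be a set of degree $\pi(\deg(C\oplus X))$. Define $\rho(Y)$ for $Y\in J$ in the same way. Then
\[
\pi(X\oplus Y)\et\pi(X)\oplus\pi(Y),\qquad
\pi(X)\lt\pi(Y)\iff X\lt C\oplus Y,
\]
and $\rho(\pi(X))\et C\oplus X$. The hypotheses are symmetric, so each result about $(\pi,I,C)$ also holds for $(\rho,J,D)$.

\section{Two jumps recover coded sets}\label{two}

Totality of $\Phi^B_e$, and Turing reducibility between joins of sets given by $B$-indices, are $\Sigma^0_3(B)$ relations. They are therefore c.e.\ in $B''$. The first lemma is a version of the effective successor coding of \cite{Sh81,NSS}.

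\begin{lem}\label{sequence}
Let $G=\bigoplus_nG_n\in I$ be $1$-generic over $C$, and let $B\gt\pi(G)$. Then $B''$ computes from $n$ a $B$-index of a set Turing equivalent to $\pi(G_n)$. Consequently $\{n:G_n\lt C\oplus Z\}$ is c.e.\ in $B''$ whenever $Z\in I$ and $\pi(Z)\lt B$.
\end{lem}
\begin{proof}
For $i<2$ put
\[
H_i=\bigoplus_{n\equiv i\ (2)}G_n,\qquad S_i=\bigoplus_{n\equiv i\ (2)}(G_n+G_{n+1}).
\]
Then $S_i$ is $1$-generic over $C\oplus H_{1-i}$. Let $n\equiv i\pmod 2$. The relations
\[
C\lt R\lt C\oplus H_{1-i},\qquad R\oplus S_i\et C\oplus G_n\oplus S_i
\]
hold for $R=C\oplus G_{n+1}$, and by Lemma \ref{facts}(iii) they determine the degree of $R$. So the degree of $\pi(G_{n+1})$ is determined by
\[
D\lt R\lt\pi(H_{1-i}),\qquad R\oplus\pi(S_i)\et\pi(G_n)\oplus\pi(S_i).
\]
Given the $n$th index, $B''$ can search for a $B$-index of such an $R$.
\end{proof}

\begin{lem}\label{double}
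If $Y\gt C$, $G$ is $1$-generic over $Y$, and $Y\oplus G\in I$, then $Y''\lt\pi(Y\oplus G)''$.
\end{lem}
\begin{proof}
Write $G=\bigoplus_jG_j$. Take uniformly $Y$-computable sets $R_n$ such that $\{n:R_n\text{ is infinite}\}\et Y''$. Let $Z_{2n}(m)=G_{2n}(k)$ if $m$ is the $k$th element of $R_n$, and let $Z_{2n+1}(m)=G_{2n+1}(m)$ if $m\notin R_n$. All other values are $0$. Put $Z=Y\oplus\bigoplus_jZ_j\lt Y\oplus G$.

If $R_n$ is finite, then $G_{2n+1}\lt Z$. Also $G_{2n}\nlt Z$, because $Y$ and the other columns of $G$ compute $Z$. If $R_n$ is infinite, then $G_{2n}\lt Z$. Also $G_{2n+1}\nlt Z$, because $G_{2n+1}\restrict R_n$ is $1$-generic over $Y$ and the rest of $G$, which compute $Z$. By Lemma \ref{sequence}, both alternatives are c.e.\ in $\pi(Y\oplus G)''$.
\end{proof}

An ideal containing $Y$ need not contain a generic over $Y$. At the price of one jump, a single generic serves for all $Y$.

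\begin{lem}\label{single}
There is a $C'$-comeager class $\mathcal M$ such that $Y'\lt\pi(Y\oplus G)''$ whenever $G\in\mathcal M$ and $Y\oplus G\in I$.
\end{lem}
\begin{proof}
Write $G=(G_{n,i})_{n\in\omega,\,i<2}$. A \emph{mixture} of $G$ is a $Z\in2^{\omega\times\omega}$ with $Z(n,m)\in\{G_{n,0}(m),G_{n,1}(m)\}$ for all $n,m$. For each $n,i,s,e$ consider the requirement
\begin{quote}
if $Z$ is a mixture and $Z(n,m)=G_{n,i}(m)$ for all $m\ge s$, then $\Phi_e^{C\oplus Z}\ne G_{n,1-i}$.
\end{quote}
We show how $C'$ extends a given condition to one that guarantees it.

We may assume that the condition specifies exactly the values $G_{n',i'}(m)$ with $n',m<\ell$, where $\ell>n,s$. List the functions $\ell\times\ell\to2$ as $\alpha_j$, $j<k$. We define finite partial functions $\beta_j$ from $(\omega\times\omega)\setminus(\ell\times\ell)$ to $2$, starting with $\beta_0=\emptyset$. If some such function $\beta\supseteq\beta_j$ makes $\Phi_e^{C\oplus(\alpha_j\cup\beta)}(\ell+j)$ converge, let $\beta_{j+1}=\beta$ and give $G_{n,1-i}(\ell+j)$ a value different from the output. Otherwise let $\beta_{j+1}=\beta_j$. Finally set $G_{n',i'}(m)=\beta_k(n',m)$ whenever the right side is defined and $(n',i')\ne(n,1-i)$. Any $Z$ as in the requirement extends $\beta_k$ and some $\alpha_j$, so the reduction fails at $\ell+j$.

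Let $\mathcal M$ consist of the $1$-generics over $C$ that lie in all the dense open sets so obtained. Given $Y$, let $Y'_m$ be the part of $Y'$ enumerated by stage $m$, and put $Z(n,m)=G_{n,Y'_m(n)}(m)$. Then $Z\lt Y\oplus G$, and $G_{n,i}\lt C\oplus Z$ iff $i=Y'(n)$. Apply Lemma \ref{sequence}.
\end{proof}

\section{Images of generics compute generics}

We show that the images of generic reals compute fast-growing functions. If they did not, the following reducibility problem would become too easy.

\begin{lem}\label{hard}
Let $C\lt X$ and $X''\lt A$, and let $S$ be a $\Sigma^0_3(A)$ set. There are $A$-computable sets $U=\bigoplus_nU_n$, $V=\bigoplus_nV_n$ and $W=\bigoplus_nW_n$, each $1$-generic over $C$, such that
\begin{enumerate}[(i)]
\item $n\in S$ iff $W_n\lt C\oplus U_n\oplus V_n$;
\item if $n\in S$, then $U_n\oplus V_n$ is Turing equivalent to a real that is $2$-generic over $X$.
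\end{enumerate}
\end{lem}
\begin{proof}
Choose an $A$-computable function $k$ such that $n\in S$ iff $\liminf_tk(n,t)<\infty$. Set $k(n,0)=0$ and successively replace $k(n,t+1)$ by its minimum with $k(n,t)+1$. This preserves the equivalence and ensures $k(n,t+1)\le k(n,t)+1$.

We build $U$, $W$ and $\Delta=\bigoplus_n\Delta_n$ by finite extensions, and put $V=U+\Delta$. Each $\Delta_n$ is divided into columns $\Delta_{n,j}$, $j\in\omega$. After each extension we pad with zeros, so that $U$ and $\Delta$ have the same domain and each $\Delta_{n,j}$ and $W_n$ is a string. For a finite or infinite binary sequence $\delta$, let $\Gamma(\delta)$ list the parities of the positions of the successive $1$s in $\delta$. Appending zeros does not affect $\Gamma(\delta)$.

There are stages of two kinds, which we interleave. At stage $e$ of the first kind, extend $U$, then $V$, then $W$, so that each is defined at $e$ and enters the $e$th dense set for $1$-genericity over $C$. All new values of $\Delta$ are $0$.

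The stages of the second kind are indexed by pairs $(n,t)$, in increasing order of $t$ for each $n$. At stage $(n,t)$ let $j=k(n,t)$ and do the following. No $1$ is added to a column $\Delta_{n,i}$ with $i<j$.
\begin{enumerate}[1.]
\item If $\Gamma(\Delta_{n,j})$ is shorter than $W_n$, extend $\Delta_{n,j}$ until the lengths are equal, making the new values of $\Gamma(\Delta_{n,j})$ agree with $W_n$.
\item Extend $(U_n,(\Delta_{n,i})_{i\ge j})$ into the first $t$ dense sets for $2$-genericity over $X$. Then extend $W_n$ to the length of $\Gamma(\Delta_{n,j})$ by copying that sequence at the new places.
\item Let $m$ be the length of $W_n$. Ask whether some extension of $(U_n,\Delta_n)$ that adds no $1$ to the columns $\Delta_{n,i}$, $i\le j$, makes $\Phi_j^{C\oplus U_n\oplus\Delta_n}(m)$ converge. If so, adopt it and make $W_n(m)$ differ from the output.
\end{enumerate}
The construction is computable in $A$, and each of $U,V,W$ is $1$-generic over $C$.

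Suppose $n\in S$ and let $j=\liminf_tk(n,t)$. The columns $\Delta_{n,i}$ with $i<j$ are finite sets, and $(U_n,(\Delta_{n,i})_{i\ge j})$ is $2$-generic over $X$ by step 2. This gives (ii) and shows that $\Delta_{n,j}$ is infinite. From some stage on, $\Delta_{n,j}$ receives $1$s only in steps 1 and 2 of stages with $k(n,t)=j$. Hence $\Gamma(\Delta_{n,j})$ agrees with $W_n$ at almost all places, and $W_n\lt U_n\oplus V_n$.

Suppose $n\notin S$. For each $j$ there is a last $t$ with $k(n,t)\le j$, and for this $t$ we have $k(n,t)=j$. No $1$ enters a column $\Delta_{n,i}$ with $i\le j$ after step 2 of stage $(n,t)$. So step 3 ensures $\Phi_j^{C\oplus U_n\oplus\Delta_n}\ne W_n$.
\end{proof}

\begin{df}
A set $A\in I$ is \emph{large} if $C''\lt A$ and $D''\lt\pi(A)$.
\end{df}

The large sets are the members of $I$ that compute $C''\oplus\rho(D'')$. If $A$ is large, then $\pi(A)$ is large with respect to $\rho$.

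\begin{thm}\label{lift}
Let $A$ be large, $C\lt X$, $X''\lt A$ and $Z'\lt\pi(A)$. Let $\mathcal C$ be a $Z'$-comeager class and $q$ a condition. There is $G\lt A$, $2$-generic over $X$, such that $Z\oplus\pi(G)$ computes a member of $\mathcal C\cap[q]$.
\end{thm}
\begin{proof}
Let $B=\pi(A)$. Given a $\Sigma^0_3(A)$ set $S$, take $U,V,W$ from Lemma \ref{hard}. By Lemma \ref{sequence}, $B''$ computes $B$-indices of sets $\tilde U_n,\tilde V_n,\tilde W_n$ equivalent to $\pi(U_n),\pi(V_n),\pi(W_n)$. We have
\[
n\in S\iff\tilde W_n\lt\tilde U_n\oplus\tilde V_n,
\]
so $S$ is c.e.\ in $B''$. Taking for $S$ the set $A''$ and its complement gives $A''\lt B''$. By symmetry $A''\et B''$.

Let $f\lt Z'\lt B$ be given by Lemma \ref{escape}. It suffices to find $G\lt A$, $2$-generic over $X$, such that $\pi(G)$ computes a function escaping $f$. Suppose there is none, and take $S=A'''$. For $n\in S$, Lemma \ref{hard}(ii) shows that the running time of a reduction of $\tilde W_n$ to $\tilde U_n\oplus\tilde V_n$ does not escape $f$. Hence $n\in S$ iff
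\[
\exists e,k\ \forall m\ \bigl(\Phi_e^{\tilde U_n\oplus\tilde V_n}(m)=\tilde W_n(m)\text{ in at most }f(m)+k\text{ steps}\bigr).
\]
Given the three indices, this is a $\Sigma^0_2(B)$ question. Thus $A'''\lt B''\et A''$, a contradiction.
\end{proof}

\section{Isomorphisms preserve the jump}\label{jumpsec}

\begin{thm}\label{cone}
Let $A$ be large. Then $\pi(A)\et A$. Moreover, if $C\lt X$ and $X''\lt A$, then $\pi(X)''\lt A$.
\end{thm}
\begin{proof}
Let $X$ be as stated and put $Y=\pi(X)$. Apply Theorem \ref{lift} with $Z=D$ to the class that Lemma \ref{single} provides for $\rho$. We obtain $G\lt A$, $2$-generic over $X$, and a member $H\lt\pi(G)$ of that class. Therefore
\begin{equation}\label{first}
Y'\lt\rho(Y\oplus H)''\lt(X\oplus G)''\et X''\oplus G\lt A.
\end{equation}

Choose $K\lt A$ such that $K$ and $K+A$ are both $2$-generic over $C$. Then \eqref{first} applies with $C\oplus K$ and with $C\oplus(K+A)$ in place of $X$, so
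\[
\pi(A)\et\pi(K)\oplus\pi(K+A)\lt A.
\]
By symmetry $A\et\rho(\pi(A))\lt\pi(A)$.

Now \eqref{first} says that $Y'\lt\pi(A)$, so Theorem \ref{lift} applies with $Z=Y$. It gives a new $G\lt A$, $2$-generic over $X$, and a set $H\lt Y\oplus\pi(G)$ that is $1$-generic over $Y$. By Lemma \ref{double} for $\rho$,
\[
Y''\lt\rho(Y\oplus H)''\lt(X\oplus G)''\lt A.\qedhere
\]
\end{proof}

It follows that $I=J$, and that the same sets are large for $\pi$ and for $\rho$. We pass from the double jump to the jump as in \cite{ShSl}.

\begin{thm}\label{jump}
If $A$ is large, $C\lt X$ and $X''\lt A$, then $\pi(X')\et\pi(X)'$.
\end{thm}
\begin{proof}
We claim that $X'$ has the greatest degree among the sets $R$ with $C\lt R\lt A$ such that
\begin{equation}\label{nocup}
A\nlt R\oplus Y\quad\text{for all }Y\gt X\text{ with }Y''\lt A.
\end{equation}
The set $X'$ satisfies \eqref{nocup}, since $X'\oplus Y\lt Y'<_{\mathrm T}Y''$. Suppose $R\lt A$ and $R\nlt X'$. By Lemma \ref{facts}(vi) and (iii) with $Z=X'$, there is $G$, $2$-generic over $X$, such that $(X\oplus G)''\et A$ and $R\nlt X'\oplus G\et(X\oplus G)'$. Theorem \ref{join} gives $Y\gt X\oplus G$ with $Y''\lt A\lt R\oplus Y$. This proves the claim.

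The claim also holds with $D$ and $\pi(X)$ in place of $C$ and $X$. By Theorem \ref{cone} for $\pi$ and $\rho$, the map $\pi$ carries the one description to the other.
\end{proof}

\section{Codes have computable values}\label{codes}

This section does not involve $\pi$. The letters $\sigma,\tau$ range over $\omega^{<\omega}$.

\begin{df}\label{codedef}
A \emph{frame} is a real $P=(x,p,y,c)$ consisting of sets $x_\sigma\in2^\omega$, numbers $p(\sigma)\in\omega$, bits $y(\sigma)$, and a set $c\in2^\omega$. It determines the bits
\[
a(\sigma)=y(\sigma)+x_\sigma(p(\sigma)),\qquad b(\sigma)=y(\sigma)+c(|\sigma|).
\]
A \emph{code over $Z$} is a pair of sets $(z,w)$ such that
\begin{gather*}
Z\lt z\lt Z\oplus x,\qquad Z\lt w\lt Z\oplus y,\\
w\lt z\oplus p\oplus a,\qquad c\lt w\oplus b.
\end{gather*}
Its \emph{value} is $\val(z)=\{\sigma:x_\sigma\lt z\}$.
\end{df}

The last reduction makes $w$ consult a bit $y(\sigma)$ with $|\sigma|=n$, for almost every $n$. Since $z$ has no access to the pointer $p(\sigma)$, it can supply that bit only by computing all of $x_\sigma$.

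\begin{thm}\label{coding}
Let the frame $P$ be $2$-generic over $Z$.
\begin{enumerate}[(i)]
\item For each $Z$-computable $g\in\omega^\omega$ there is a code over $Z$ whose value is $\{g\restrict n:n\in\omega\}$.
\item If the value of a code over $Z$ consists of pairwise compatible strings, then their union is a total function computable in $Z$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $z=Z\oplus\bigoplus_nx_{g\restrict n}$ and $w=Z\oplus(y(g\restrict n))_{n\in\omega}$. The definitions of $a$ and $b$ show that this is a code. If $\sigma$ is not an initial segment of $g$, then $z$ is computable from $Z$ and $(x_\tau)_{\tau\ne\sigma}$, so $x_\sigma\nlt z$.

(ii) Fix reductions $w=\Psi(y)$, $c=\Lambda(w,b)$ and $w=\Xi(z,p,a)$, where $\Psi$ has the additional oracle $Z$. The pair $(y,c)$ is $2$-generic over $Z$. The pair $(p,a)$ is $2$-generic over $Z\oplus x$, being the image of $(p,y)$ under an $x$-computable homeomorphism. By Lemma \ref{facts}(v) there are a finite set $K\subseteq\omega^{<\omega}$ and a number $N$, exceeding the lengths of the strings in $K$, with the following properties.
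\begin{enumerate}[(A)]
\item Let $(y^*,c^*)$ be $1$-generic over $Z$, with $y^*\restrict K=y\restrict K$ and $c^*\restrict N=c\restrict N$. Then $\Psi(y^*)$ is total and $\Lambda(\Psi(y^*),b^*)=c^*$, where $b^*(\sigma)=y^*(\sigma)+c^*(|\sigma|)$.
\item Let $(p^*,a^*)$ be a finite variant of $(p,a)$ that agrees with it on $K$. Then $\Xi(z,p^*,a^*)$ is total and equals $\Psi(y^*)$, where $y^*(\sigma)=a^*(\sigma)+x_\sigma(p^*(\sigma))$.
\end{enumerate}
Call $\sigma\notin K$ \emph{sensitive} if there are a number $r$ and conditions $\eta_0,\eta_1$ on $y$ such that
\[
\Psi(\eta_0)(r)\mathord\downarrow\ne\Psi(\eta_1)(r)\mathord\downarrow,
\]
where $\eta_0$ and $\eta_1$ extend $y\restrict K$, have the same domain, agree off $\sigma$, and satisfy $\eta_i(\sigma)=i$. The set of sensitive strings is c.e.\ in $Z$.

\emph{For each $n\ge N$ there is a sensitive string of length $n$.} Obtain $(y^*,c^*)$ from $(y,c)$ by flipping $c(n)$ and all $y(\sigma)$ with $|\sigma|=n$. This is a computable homeomorphism, so (A) applies. Since $b^*=b$ and $c^*\ne c$, we have $\Psi(y^*)(r)\ne\Psi(y)(r)$ for some $r$. By the use principle, flipping finitely many of these bits of $y$ already changes the output at $r$. Flip them one at a time. By (A), $\Psi$ is total at each intermediate real, so some single flip changes the output at $r$. The corresponding string is sensitive.

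\emph{Each sensitive $\sigma$ belongs to $\val(z)$.} Fix witnesses $r,\eta_0,\eta_1$. Let $a^*$ be the finite variant of $a$ given by $a^*(\sigma)=0$ and
\[
a^*(\tau)=\eta_0(\tau)+x_\tau(p(\tau))\qquad(\tau\in\operatorname{dom}\eta_0,\ \tau\ne\sigma).
\]
For $m\in\omega$, let $p_m$ be $p$ with its value at $\sigma$ changed to $m$. Then (B) applies to $(p_m,a^*)$, and the resulting $y^*$ extends $\eta_{x_\sigma(m)}$. So the output $\Xi(z,p_m,a^*)(r)$ determines $x_\sigma(m)$. Thus $x_\sigma\lt z\oplus p\oplus a$. Lemma \ref{facts}(iii), applied over $Z\oplus x$, gives $x_\sigma\lt z$.

Hence $Z$ computes a member of $\val(z)$ of each length $n\ge N$, which proves (ii).
\end{proof}

\section{Reductions are locally uniform}\label{uniform}

Fix a large set $A$ and a set $T\gt D$ with $T''\lt A$. Put $X=\rho(T)$. Theorem \ref{cone}, for $\pi$ and $\rho$, justifies the following choices.
\begin{itemize}
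\item Let $L=\bigoplus_nL_n$ satisfy $L'\et X'$ and have every $X$-computable set among its columns. To obtain it, apply the low basis theorem \cite{JS} to the nonempty $\Pi^0_1(X)$ class of sets $L$ such that $L_e(m)=\Phi^X_e(m)$ whenever the right side converges to $0$ or $1$.
\item Since $\pi(L)''\lt A$, Lemma \ref{facts}(vi) with $Z=\pi(L)'$ yields $T_1\gt\pi(L)$ with $T_1''\et A$. Put $X_1=\rho(T_1)$.
\item Let $P\lt A$ be a frame that is $2$-generic over $X_1$. Put $Q=\pi(X_1\oplus P)$.
\end{itemize}
Thus $X\lt L\lt X_1$, $T\lt T_1\lt Q$, $(X_1\oplus P)''\lt A$ and $Q''\lt A$.

\begin{df}
A real $U\lt A$ is \emph{good} if $P$ is $2$-generic over $\rho(T_1\oplus U)$.
\end{df}

If $U$ is good, so is every real computable in $T_1\oplus U$. There are only countably many good reals, but they satisfy an effective category theorem.

\begin{lem}\label{good}
Every $A$-comeager class has a good member in every $[q]$.
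\end{lem}
\begin{proof}
We may assume that all members of the class are $2$-generic over $T_1$. Since $A\et(T_1')'$, Theorem \ref{lift} gives $G\lt A$, $2$-generic over $X_1\oplus P$, and a member $U\in[q]$ of the class with $U\lt T_1'\oplus\pi(G)\lt A$. Then $(T_1\oplus U)''\lt A$. Two applications of Theorem \ref{jump} for $\rho$ give
\[
\rho(T_1\oplus U)'\et\rho(T_1'\oplus U)\lt\rho(T_1')\oplus G\et X_1'\oplus G.
\]
Now $P$ is $1$-generic over $X_1'$ and $G$ is $1$-generic over $X_1'\oplus P$. Hence $P$ is $1$-generic over $X_1'\oplus G$, and $U$ is good.
\end{proof}

\begin{df}
For $\psi:\Z^{<\omega}\to\Z$ and $v\in\Z^\omega$, define $\psi\cdot v\in\Z^\omega$ by
\[
(\psi\cdot v)(k)=v(k)+\psi(v\restrict k).
\]
The pair $(\psi,v)$ is \emph{typical} if it is good and $2$-generic over $Q$.
\end{df}

Given $\psi$, each of $v$ and $\psi\cdot v$ computes the other.

\begin{thm}\label{local}
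There are a condition $q$, Turing functionals $\Theta_+,\Theta_-$, and partial maps $F_1,F_2,F_3$ into $\omega^\omega$ such that for every typical $(\psi,v)\in[q]$:
\begin{enumerate}[(i)]
\item $F_1(\psi)\lt\rho(T\oplus\psi)$ and $F_2(v)\lt\rho(T\oplus v)$;
\item $F_3(\psi\cdot v)=\Theta_+(F_1(\psi),F_2(v))$ and $F_2(v)=\Theta_-(F_1(\psi),F_3(\psi\cdot v))$;
\item $F_2(v)\nlt X$.
\end{enumerate}
\end{thm}
\begin{proof}
We first transport Definition \ref{codedef} by $\pi$. Say that an index $e$ is \emph{valid at} a real $u$ if $\Phi_e^{Q\oplus u}$ is a set $\tilde z\oplus\tilde w$ satisfying
\begin{gather*}
T\oplus u\lt\tilde z\lt T\oplus u\oplus\pi(x),\qquad
T\oplus u\lt\tilde w\lt T\oplus u\oplus\pi(y),\\
\tilde w\lt\tilde z\oplus\pi(p\oplus a),\qquad
\pi(c)\lt\tilde w\oplus\pi(b).
\end{gather*}
Let $\sigma\in\val_e(u)$ mean that $e$ is valid at $u$ and $\pi(x_\sigma)\lt\tilde z$. If $u\lt A$ and $e$ is valid at $u$, then $(\rho(\tilde z),\rho(\tilde w))$ is a code over $\rho(T\oplus u)$ with value $\val_e(u)$. Every code over $\rho(T\oplus u)$ arises in this way, up to Turing equivalence. Validity and the relation $\sigma\in\val_e(u)$ are $\Sigma^0_3(Q)$ properties of $u$. By Lemma \ref{sequence} and $Q''\lt A$, their indices can be computed from $e$ and $\sigma$ with oracle $A$.

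For a pair $(\psi,v)$ write
\[
u_1=\psi,\qquad u_2=v,\qquad u_3=\psi\cdot v,\qquad u_4=T_1\oplus\psi\oplus v.
\]
Let $\vec e=(e_1,e_2,e_3,e_4,e_+,e_-)$ be a tuple of indices. Let $\mathcal K_{\vec e}$ be the $\Pi^0_1(L)$ class of all $(g_1,g_2,g_3,g_4)\in(\omega^\omega)^4$ such that $g_2\in2^\omega$ and, for every $n$,
\begin{gather*}
\Phi_{e_+}^{g_1\oplus g_2}(n)=g_3(n)\quad\text{and}\quad\Phi_{e_-}^{g_1\oplus g_3}(n)=g_2(n)\quad\text{in at most $g_4(n)$ steps},\\
g_2\restrict g_4(n)\ne L_n\restrict g_4(n).
\end{gather*}
Let $\mathcal O_{\vec e}$ be the set of pairs $(\psi,v)$ such that $e_j$ is valid at $u_j$ for $j=1,\dots,4$. Let $\mathcal N_{\vec e}$ be the set of pairs for which one of the following holds:
\begin{itemize}
\item some $\val_{e_j}(u_j)$ contains two incompatible strings;
\item there are $\sigma_j\in\val_{e_j}(u_j)$, $j=1,\dots,4$, such that $(\sigma_1,\dots,\sigma_4)$ is enumerated by $L$ as a condition disjoint from $\mathcal K_{\vec e}$.
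\end{itemize}
By Lemma \ref{facts}(v), there are uniformly $A$-open sets $\mathcal O^*_{\vec e}$ and $\mathcal N^*_{\vec e}$ that agree with $\mathcal O_{\vec e}$ and $\mathcal N_{\vec e}$ on the pairs that are $2$-generic over $Q$.

\emph{Every typical pair lies in some $\mathcal O_{\vec e}\setminus\mathcal N_{\vec e}$.} For $j\le3$ let $g_j$ be the set $\rho(T\oplus u_j)$. Since $\rho$ preserves joins, $g_3\lt g_1\oplus g_2$ and $g_2\lt g_1\oplus g_3$. Let $e_+,e_-$ be indices for these reductions. As $v\nlt T_1$, we have $g_2\nlt X_1$, so $g_2$ differs from every $L_n$. Hence there is
\[
g_4\lt L\oplus g_1\oplus g_2\lt\rho(T\oplus u_4)
\]
that satisfies the conditions defining $\mathcal K_{\vec e}$. The pair is good, so $P$ is $2$-generic over each $\rho(T\oplus u_j)$. By Theorem \ref{coding}(i) we can choose $e_j$ valid at $u_j$ with $\val_{e_j}(u_j)=\{g_j\restrict n:n\in\omega\}$. This proves the assertion.

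Suppose that $\mathcal N^*_{\vec e}$ were dense in $[r]$ for every $\vec e$ and every condition $r$ enumerated into $\mathcal O^*_{\vec e}$. For these $\vec e$ and $r$, the unions of $\mathcal N^*_{\vec e}$ with the complement of $[r]$ would form a uniformly $A$-open sequence of dense sets. By Lemma \ref{good}, some typical pair would lie in all of them. This contradicts the preceding paragraph. So there are $\vec e$ and $q$ with
\[
[q]\subseteq\mathcal O^*_{\vec e}\setminus\mathcal N^*_{\vec e}.
\]

Put $\Theta_\pm=\Phi_{e_\pm}$, and let $F_j(u)=\bigcup\val_{e_j}(u)$ whenever this is a total function. Let $(\psi,v)\in[q]$ be typical. By Theorem \ref{coding}(ii), $F_j(u_j)$ is defined and computable in $\rho(T\oplus u_j)$ for $j=1,\dots,4$. The quadruple of these functions lies in $\mathcal K_{\vec e}$, since $(\psi,v)\notin\mathcal N_{\vec e}$. This gives (i) and (ii). It also shows that $F_2(v)$ is a set different from every $L_n$, which gives (iii).
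\end{proof}

\section{Main result}

\begin{thm}\label{recover}
If $T\gt D$ and $T''\in J$, then $T\lt\rho(T)$.
\end{thm}
\begin{proof}
Choose a large $A\gt T''$, and adopt the notation of Section \ref{uniform} and Theorem \ref{local}. By extending $q$, we may assume that it specifies an initial segment $s\in\Z^\ell$ of $v$ and finitely many values of $\psi$, all at strings of length less than $\ell$.

Suppose $T\nlt X$. Since $T\in I$, the set $\pi(T)\lt A$ is defined, and $\pi(T)\nlt\pi(X)\et T$. By Lemmas \ref{facts}(iv) and \ref{good} there is a good real
\[
U=(\psi,r),\qquad r=(r_{n,i})_{n\in\Z,\,i<2},\quad r_{n,i}\in\Z^\omega,
\]
such that $U$ is $2$-generic over $Q$, $\psi$ has the values specified by $q$, and
\begin{equation}\label{avoid}
\pi(T)\nlt T\oplus U.
\end{equation}
Let $v_{n,i}=s^\frown\langle n\rangle^\frown r_{n,i}$.

We claim that for each $T$-computable $\varepsilon:\Z\to2$, the sequence $(F_2(v_{n,\varepsilon(n)}))_{n\ge0}$ is uniformly computable in $\rho(T\oplus U)$. Write $v_n=v_{n,\varepsilon(n)}$. Define $\chi:\Z^{<\omega}\to\Z$ by
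\[
\chi(v_{n+1}\restrict k)=\psi(v_n\restrict k)+v_n(k)-v_{n+1}(k)\qquad(n\in\Z,\ k\in\omega),
\]
and let $\chi$ agree with $\psi$ at all other strings. This is consistent. For $k<\ell$ the right side is $\psi(s\restrict k)$, for $k=\ell$ it is $\psi(s)-1$, and for $k>\ell$ the string $v_{n+1}\restrict k$ determines $n$. By construction
\[
\chi\cdot v_{n+1}=\psi\cdot v_n.
\]
The map $\psi\mapsto\chi$ permutes the coordinates and adds an integer to each. It is a $(T\oplus r)$-computable homeomorphism, so $\chi$, like $\psi$, is $2$-generic over $Q\oplus r$. The pairs $(\psi,v_n)$ and $(\chi,v_n)$ are therefore $2$-generic over $Q$. They lie in $[q]$, and they are good because $T\oplus U$ computes them. Theorem \ref{local}(ii) now gives
\[
F_2(v_{n+1})=\Theta_-\bigl(F_1(\chi),\,\Theta_+(F_1(\psi),F_2(v_n))\bigr)
\]
for all $n$. Iterating this identity computes $F_2(v_n)$, uniformly in $n\ge0$, from $F_1(\psi)\oplus F_1(\chi)\oplus F_2(v_0)$. That oracle is computable in $\rho(T\oplus U)$ by Theorem \ref{local}(i), and the claim follows.

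Next, $F_2(v_{n,0})\ne F_2(v_{n,1})$ for every $n$. Indeed, a common value $g$ would satisfy $\pi(g)\lt T\oplus v_{n,i}$ for both $i$. Lemma \ref{facts}(iii) would give $\pi(g)\lt T$, that is $g\lt X$, contrary to Theorem \ref{local}(iii).

Apply the claim to the two constant functions and to the characteristic function of $T$. Given $n\ge0$, the oracle $\rho(T\oplus U)$ finds a place where $F_2(v_{n,0})$ and $F_2(v_{n,1})$ differ. It evaluates $F_2(v_{n,T(n)})$ there and so learns $T(n)$. Thus $T\lt\rho(T\oplus U)$. Applying $\pi$ contradicts \eqref{avoid}.
\end{proof}

It remains to reach the degrees whose double jumps lie outside the ideal. We use joins and meets of generics, following Jockusch and Posner \cite{JP81}.

\begin{proof}[Proof of Theorem \ref{main}]
We have seen that $I=J$. Let $X\in I$ be a set with $X\gt C$. We show that $\pi(X)\et X$ in three steps.

First suppose $X''\in I$. Then $\pi(X)''\in J$ by Theorem \ref{cone}. Theorem \ref{recover} and its counterpart for $\pi$ give
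\[
X\lt\pi(X)\lt\rho(\pi(X))\et X.
\]
In particular $C\et\pi(C)\et D$.

Next suppose $X'\in I$. Choose $(G_0,G_1)\lt X'\oplus C''$, $1$-generic over $X$, such that each $G_i$ and each $G_i+X$ is $2$-generic over $C$. By the first step, $\pi$ fixes the degrees of $C\oplus G_i$ and $C\oplus(G_i+X)$. It therefore fixes their join, which is the degree of $X\oplus G_i$. The degree of $X$ is the meet of these two joins, so it is fixed as well.

Finally let $X$ be arbitrary. If $G\in I$ is $1$-generic over $C$, then $(C\oplus G)'\et C'\oplus G\in I$, so the degree of $C\oplus G$ is fixed by the second step. If $C'\lt X$, choose $G\lt X$ such that $G$ and $G+X$ are $1$-generic over $C$. Then the degree of $X$ is a join of two fixed degrees. If $C'\nlt X$, Lemma \ref{facts}(vii) gives $(G_0,G_1)\lt X\oplus C'$ that is $1$-generic over $X$. The sets $G_i$ and $G_i+X$ lie in $I$ and are $1$-generic over $C$. As in the second step, the degree of $X$ is a meet of joins of fixed degrees.
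\end{proof}

\section{The degrees below \texorpdfstring{$\mathbf 0'$}{0'}}\label{below}

Corollary \ref{cases} shows that $\D(\le\mathbf 0^{(n)})$ is rigid for every $n\ge2$. The case $n=1$ is not covered.

\begin{que}
Is every ideal containing $\mathbf 0'$ rigid? In particular, is $\D(\le\mathbf 0')$ rigid?
\end{que}

By \cite{SlSo}, the latter is equivalent to the biinterpretability of $\D(\le\mathbf 0')$ with first-order arithmetic. Our argument does not reach this case. Theorem \ref{coding}(ii) needs a $2$-generic frame, so that the reductions remain total when the frame is perturbed. Theorem \ref{local} needs $2$-generic pairs, so that the $\Sigma^0_3$ failures collected in $\mathcal N_{\vec e}$ form an open set. No $2$-generic real is computable in $\emptyset'$.

\newpage
\end{document}
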